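\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,xcolor}
\usepackage[colorlinks=true]{hyperref}
\definecolor{light-gray}{gray}{0.88}
\newcommand{\stored}[1]{\par\smallskip\noindent\colorbox{light-gray}{\parbox{\dimexpr\linewidth-2\fboxsep}{#1}}\par\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Ot}{\tilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\C}{\mathcal C}

\title{\~{O}ptimal Reachability Labeling in Planar Graphs\\ under Any Number of Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every directed planar graph $G$ has vertex labels of size $\Ot(1)$ with the following property. For any vertices $s,t$ and any set $F$ of $k$ vertices, the labels of $s$, $t$ and $F$ determine in $\Ot(k)$ time whether $s$ can reach $t$ in $G\setminus F$. The labels do not depend on $k$. Such labels were previously known only for $k=1$. For $k=2$, not even a centralized oracle with $\Ot(n)$ size and $\Ot(1)$ query time was known.
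\end{abstract}

\section{Introduction}

When some vertices of a network fail, the first question is which of the others can still reach each other. We study how much information is needed to answer it in a directed planar graph with $n$ vertices. Throughout, $\Ot(\cdot)$ hides factors polylogarithmic in $n$.

\paragraph{Reachability oracles.}
Without failures the problem is well understood. Thorup~\cite{Thorup} decomposed planar digraphs along directed paths and obtained an oracle with $\Ot(n)$ size and $\Ot(1)$ query time. His oracle can be distributed into \emph{labels} of size $\Ot(1)$, so that a query reads only the labels of its two vertices. Holm, Rotenberg and Thorup~\cite{HRT} later achieved linear size and constant query time.

\paragraph{Fault-tolerant reachability oracles.}
For one failure, Italiano, Karczmarz and Parotsidis~\cite{IKP} gave a planar oracle with $O(n\log n)$ size and $O(\log n)$ query time. For $k\ge 2$ failures, the known solutions lose a polynomial factor in either size or query time. The planar distance oracle of Charalampopoulos, Mozes and Tebeka~\cite{CMT} has $\Ot(n)$ size and $\Ot(\sqrt{kn})$ query time. The oracle of van den Brand and Saranurak~\cite{BS} for general graphs has query time polynomial in $k$, but size $\Ot(n^2)$. Dynamic planar reachability also takes polynomial time per update~\cite{DS,KW}. Faster small oracles are known for more restricted questions, such as reachability from a fixed source under two failures~\cite{Choudhary}, or strong connectivity of the whole graph under a constant number of failures~\cite{ASW}.

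\paragraph{Fault-tolerant reachability labeling.}
A fault-tolerant labeling must answer a query from the labels of $s$, $t$ and the failed vertices alone. In \emph{undirected} planar graphs, polylogarithmic labels handle any number of failures, both for connectivity~\cite{CGKT} and for approximate distances~\cite{ACG}. In directed planar graphs, Chechik, Mozes and Weimann~\cite{CMW} obtained reachability labels of size $\Ot(1)$ for a single failure. Boneh, Chechik, Golan, Mozes and Weimann~\cite{BCGMW} extended them to $(1+\varepsilon)$-approximate distances, still for a single failure. Both papers name multiple failures as a next goal.

\paragraph{Our results.}
We settle the reachability question up to polylogarithmic factors, for all $k$ at once.

\begin{theorem}\label{thm:main}
Given a directed planar graph $G$, one can compute in polynomial time a label of $\Ot(1)$ bits for each vertex, such that the following holds. For any vertices $s,t$ and any set $F$ of $k\ge1$ vertices, the labels of $s$, $t$ and the vertices of $F$ suffice to decide, deterministically and in $\Ot(k)$ time, whether $t$ is reachable from $s$ in $G\setminus F$.
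\end{theorem}

Edge failures are handled by subdividing the edges. Storing all the labels gives an oracle with $\Ot(n)$ size and $\Ot(k)$ query time. The exponent of the logarithm is a large absolute constant, which we have not optimized. We do not obtain near-linear preprocessing time, and we do not treat approximate distances.

The scheme of~\cite{CMW} follows the replacement path. We look instead for the cut that destroys all replacement paths. This cut is a cycle in the dual graph that winds around $s$ and not around $t$, and the failures break it into segments. Its winding number is a sum over the segments, and the best value for one segment depends on four objects only: $s$, $t$, and the two ends of the segment. So any number of failures reduces to a \emph{four-point function}, and most of the paper is about labeling this function exactly. We move each of the four points onto a directed path known to all of them, and then slide it to an end of that path. Directed cycles can prevent a point from sliding. However, the function is symmetric between the graph and its dual, and among any three of the points one can always slide.

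We use Thorup's layering and path separators~\cite{Thorup}. Letting one vertex store information on behalf of another, in particular for the ends of separator paths, follows~\cite{CMW}. The correspondence between planar flows and dual potentials is classical, see~\cite{KNK,Erickson}. Duality was applied to deletions in planar digraphs in~\cite{IKLS}, and separation by obstacles was expressed through cycles in an auxiliary graph in~\cite{KLSSX}.

\section{Preliminaries}\label{sec:prelim}

All embedded graphs lie on the sphere, have $O(n)$ edges, and may have loops and parallel edges. A \emph{walk} respects edge directions, while a \emph{route} may traverse an edge either way. We identify a route with the vector that counts its traversals of each edge, a backward traversal counting $-1$. We write $\ip XY=\sum_e X_eY_e$.

We use two results as black boxes. Planar digraphs have labels of size $\Ot(1)$ that decide reachability in $\Ot(1)$ time~\cite{Thorup}. A negative cycle in a digraph with $m$ edges and integer weights of absolute value $n^{O(1)}$ can be detected deterministically in $\Ot(m)$ time~\cite{HJS}; see~\cite{BNW} for the earlier randomized algorithm.

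\paragraph{Duality.}
An \emph{instance} consists of a connected plane digraph $\Gamma$, its dual $\Gamma^*$, and an undirected spanning tree $T$ of $\Gamma$. The two graphs share their edge set, and in $\Gamma^*$ an edge leads from the face on its left to the face on its right. The edges outside $T$ form a spanning tree $T^*$ of $\Gamma^*$. We write $T[s,t]$ and $T^*[a,b]$ for tree routes.

The circulations of $\Gamma$ and those of $\Gamma^*$ are orthogonal complements. In particular, no edge lies on both a closed walk and a closed dual walk. Let $X$ be a route from $s$ to $t$ and $Y$ a dual route from $a$ to $b$. Expanding $\ip{X-T[s,t]}{Y-T^*[a,b]}=0$ gives
\begin{equation}\label{eq:split}
\ip XY=\ip X{T^*[a,b]}+\ip{T[s,t]}Y .
\end{equation}

\begin{lemma}\label{lem:cut}
Let $E'$ be a set of edges. Then $t$ is unreachable from $s$ in $\Gamma\setminus E'$ iff some closed dual route $Z$, all of whose backward edges are in $E'$, has $\ip{T[s,t]}Z<0$.
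\end{lemma}
\begin{proof}
If an $s$-to-$t$ walk $R$ avoids $E'$, then $\ip{T[s,t]}Z=\ip RZ\ge0$. Otherwise, let $S$ be the set reachable from $s$ in $\Gamma\setminus E'$. Put $+1$ on the edges entering $S$ and $-1$ on those leaving $S$, which are all in $E'$. This is a dual circulation whose product with $T[s,t]$ is $-1$. It decomposes into closed routes that follow these signs, and one of them is negative.
\end{proof}

\begin{lemma}\label{lem:lp}
For any vectors $X,Y\ge0$ there are vectors $X',Y'\ge0$ and a spanning tree $S$ of $\Gamma$ such that $X'-X$ is a circulation, $Y'-Y$ is a dual circulation, $X'$ vanishes outside $S$, and $Y'$ vanishes on $S$.
\end{lemma}
\begin{proof}
Minimize $\ip{X'}Y$ over all $X'\ge0$ that differ from $X$ by a circulation. This uncapacitated minimum cost flow problem is feasible and bounded, so it has an optimal basis $S$. The tree $S$ supports an optimal $X'$, and the reduced costs $Y'$ are nonnegative and vanish on $S$. The vector $Y'-Y$ consists of potential differences, so it is a dual circulation.
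\end{proof}

\paragraph{The four-point function.}
Let $s,t$ be vertices and $a,b$ faces. We call them the four \emph{roles}. The \emph{weight} of a route $X$ is $\ip X{T^*[a,b]}$, and the weight of a dual route $Y$ is $\ip{T[s,t]}Y$. Routes in $T$ have weight $0$. A simple closed route has weight $-1$, $0$ or $1$, by the Jordan curve theorem. If $a$ reaches $b$, then closed walks have nonnegative weight, by~\eqref{eq:split}.

The quadruple is \emph{feasible} if there are an $s$-to-$t$ walk $R$ and an $a$-to-$b$ dual walk $Q$. By~\eqref{eq:split} their weights sum to $\ip RQ\ge0$, and by Lemma~\ref{lem:lp} some such pair is edge-disjoint. We may therefore define
\[
\Delta(s,t;a,b)=\min_R\ip R{T^*[a,b]}=-\min_Q\ip{T[s,t]}Q ,
\]
and \emph{$R$ and $Q$ are both optimal iff they are edge-disjoint}. We set $\Delta=+\infty$ if only $Q$ exists, and $\Delta=-\infty$ if only $R$ exists.

Up to reflecting the sphere, we get another instance by reversing $\Gamma$, by reversing $\Gamma^*$, or by exchanging the two graphs. The first operation swaps $s$ with $t$, and the second swaps $a$ with $b$. The third swaps $(s,t)$ with $(a,b)$ and negates $\Delta$. Hence a statement about one role applies, \emph{by symmetry}, to every role.

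\paragraph{Layers.}
Fix a root $v_0$ in a connected digraph, and let $\Lambda_0$ be the set reachable from it. Let $\Lambda_i$ be the set that reaches $\Lambda_{i-1}$ if $i$ is odd, and the set reachable from $\Lambda_{i-1}$ if $i$ is even. The \emph{layer} $\lambda(v)$ is the least $i$ with $v\in\Lambda_i$. Every walk stays within two consecutive layers. A spanning tree rooted at $v_0$ is \emph{layered} if $\lambda$ never decreases away from the root, and the edge above $v$ points down exactly when $\lambda(v)$ is even. Growing the sets $\Lambda_i$ by graph searches produces such a tree~\cite{Thorup}. We need one tree that serves both $\Gamma$ and $\Gamma^*$.

\begin{lemma}\label{lem:double}
For any root vertex and root face, there is a layered spanning tree $T$ of $\Gamma$ such that $T^*$ is layered in $\Gamma^*$.
\end{lemma}
\begin{proof}
Take any layered tree $T_0$ and a sufficiently small $\epsilon=\Theta(1/n)$. Let $X=\sum_v(-\epsilon)^{\lambda(v)}T_0[v_0,v]$. On the edge above $v$ the terms of layer $\lambda(v)$ dominate, so $X\ge0$. Define $Y\ge0$ in the same way in $\Gamma^*$, and let $T$ be the tree given by Lemma~\ref{lem:lp}. Since $X'$ is supported on $T$, it equals $\sum_v(-\epsilon)^{\lambda(v)}T[v_0,v]$.

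Let $m(v)$ be the least layer in the subtree of $v$ in $T$. As $X'\ge0$, the edge above $v$ points down exactly when $m(v)$ is even. Also, $m$ never decreases away from the root. Induction along a root path now gives $v\in\Lambda_{m(v)}$. Thus $m=\lambda$, and $T$ is layered. The same argument applies to $Y'$ and $T^*$.
\end{proof}

A \emph{hub} is a directed path in $T$, possibly a single vertex, and a \emph{dual hub} is a directed path in $T^*$. We order the vertices of a hub along its direction. An instance is \emph{tame} if every path of $T$ splits into $O(1)$ hubs and every path of $T^*$ splits into $O(1)$ dual hubs.

\paragraph{The decomposition tree.}
Consider a tame instance, and cut the sphere open along $T$. The non-tree edges become non-crossing \emph{chords} of a disk. We add $O(n)$ dummy chords inside faces so that each cell of the disk has at most three chords. We also give each vertex and each face a private cell, its \emph{home}, enclosed by a dummy loop at that vertex or inside that face. Dummy chords are not edges of $\Gamma$.

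The cells form a tree of degree at most three. Recursively splitting it at a balanced chord gives a decomposition tree of depth $O(\log n)$, whose nodes are sets of cells called \emph{pieces}. A piece \emph{contains} a vertex or a face if it contains its home. A vertex or face \emph{sees} a piece if the parent of the piece contains it. It sees only $O(\log n)$ pieces.

The \emph{path of a chord} is the path of $T$ between its ends. The two form a simple closed curve, and we split the path into $O(1)$ maximal hubs. A piece $H$ is separated from the other cells by $O(\log n)$ chords. Their paths form the \emph{boundary} of $H$, and the cells beyond each such chord form a \emph{hole}.

Let $\Gamma_H$ be obtained by deleting the non-tree edges that border no cell of $H$. It is a tame instance with the same tree $T$, and we denote its four-point function by $\Delta_H$. Each face $a$ lies in a face $a_H$ of $\Gamma_H$. If the home of $a$ is in a hole, then $a_H$ depends only on the hole. A walk in $\Gamma_H$ has the same weight for $(a_H,b_H)$ as for $(a,b)$. We will often use the following observation.
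\begin{quote}
$(\dagger)$ A walk that starts at a vertex incident to a cell of $H$ stays in $\Gamma_H$ up to its first boundary vertex. If it never meets the boundary, then $H$ contains its last vertex.
\end{quote}
The \emph{dual decomposition} is the same construction for $\Gamma^*$ and $T^*$.

\paragraph{Portals.}
Fix a hub $P$ and faces $a,b$. An \emph{entry} of $s$ is a walk from $s$ that meets $P$ only at its last vertex. A subset of $P$ is a set of \emph{entry portals} for $s$ if, for every entry $R$ ending at a vertex $v$, it contains some $x\le v$ with $\Delta(s,x;a,b)$ at most the weight of $R$. Since $P$ has weight zero, $R$ can then be replaced by a walk through $x$ at no cost. \emph{Exit portals} are defined by reversing $\Gamma$.

\begin{lemma}\label{lem:portals}
If no closed walk has negative weight, then every vertex has a set of at most two entry portals on $P$.
\end{lemma}
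\begin{proof}
Delete the edges that leave vertices of $P$, and take a shortest path tree from $s$. Consider its paths to two vertices of $P$. After their last common vertex, they form a simple closed route with a subpath of $P$. So their weights differ by at most one. For each of the at most two weights, take the first vertex of $P$ that attains it.
\end{proof}

\section{The Labeling}\label{sec:labeling}

In this section we derive Theorem~\ref{thm:main} from the following \emph{secondary labeling}, which involves no failures. It is constructed in Sections~\ref{sec:known} and~\ref{sec:general}.

\begin{theorem}\label{thm:secondary}
The vertices and faces of a tame instance have labels of size $\Ot(1)$ with the following property. Suppose we are given the labels of faces $a,b$, where $a$ reaches $b$, and of a set $U$ of vertices. Then in $\Ot(|U|)$ time we can build a weighted digraph that contains $U$, has no negative cycle, and has distance $\Delta(u,u';a,b)$ from $u$ to $u'$ for all $u,u'\in U$.
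\end{theorem}

We will use the dual form: from the labels of $s$, $t$ and a set of faces, it represents the minimum weights of dual walks between these faces.

\subsection{From failures to negative cycles}

We may assume that $G$ is simple and connected, and that $s,t\notin F$. We begin with Thorup's reduction. Let $G_i$ be the subgraph induced by layers $i$ and $i+1$. If $i>0$, add a root obtained by contracting a layered tree on the earlier layers, keeping only the tree edges between it and layer $i$. This root is a source or a sink, so it creates no new paths between other vertices. Each vertex lies in at most two graphs $G_i$, each path of $G$ lies in one of them, and each $G_i$ has at most three layers. We may thus assume that $G$ has at most three layers.

Obtain $\Gamma$ by replacing each vertex $v$ by a small directed cycle with one vertex for each incident edge. The face inside the cycle is the \emph{center} of $v$. We orient the cycle so that the center is a source of $\Gamma^*$. The failure of $v$ is equivalent to deleting the edges of its cycle. From now on $s$ and $t$ denote fixed vertices on their cycles, and $F$ denotes the set of failed centers. Choose $T$ by Lemma~\ref{lem:double}. Since $\Gamma$ has at most three layers, every path of $T$ splits into $O(1)$ hubs.

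Using Thorup's labels, we first check that $s$ reaches $t$ without failures. A \emph{segment} from a center $a$ to a center $f$ is a dual walk from $a$, followed by one backward traversal of an edge that leaves $f$. We allow $a=f$. No closed dual walk is negative, and a backward traversal of a deleted edge ends at a failed center. So Lemma~\ref{lem:cut} gives:
\begin{quote}
$t$ is unreachable from $s$ after the failures iff some cyclic sequence of segments between centers of $F$ has negative total weight.
\end{quote}
Two obstacles remain before we can apply Theorem~\ref{thm:secondary}. The dual may have many layers, and a center may have many edges.

\subsection{When the dual has many layers}

Here $\lambda$ denotes the layers of $\Gamma^*$. A \emph{cluster} of level $j$ is a connected component, ignoring directions, of the subgraph of $\Gamma^*$ induced by the faces with $\lambda\ge j$. The clusters form a tree under inclusion. The \emph{window} $\Sigma$ of a cluster $\C$ of level $j$ consists of its faces with $\lambda\le j+4$. A face lies in at most five windows. We \emph{assign} a center $a$ to the cluster of level $\max(0,\lambda(a)-2)$ that contains it. Every segment from $a$ stays in the window of this cluster.

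Define an instance $\Gamma_\C$ as follows. In $\Gamma^*$, delete each edge of $T$ that does not have both ends in $\Sigma$, and contract each edge of $T^*$ whose lower end is outside $\Sigma$. What remains is $\Gamma^*[\Sigma]$ and, if $j>0$, a contracted root $\rho$. The edges at $\rho$ are edges of $T^*$ between layers $j-1$ and $j$. Hence $\rho$ is a source or a sink, and no center assigned to $\C$ reaches it. In $\Gamma$, these operations contract tree edges and delete non-tree edges. So $\Gamma_\C$ is tame, and dual routes inside $\Sigma$ keep their weights when vertices are replaced by their images.

A vertex cannot afford a label in every $\Gamma_\C$. The next claim lets it use a default vertex in most of them.

\begin{claim}\label{claim:default}
For every vertex $u$ and cluster $\C$ there are a vertex $u_\C$ and a function $h_u$ on $\Sigma$ such that
\[
\ip{T[u_\C,u]}Y=h_u(c')-h_u(c)
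\]
for every dual route $Y$ from $c$ to $c'$ inside $\Sigma$. For each $u$, we have $u_\C=u$ for $O(\log n)$ clusters. For all other clusters, $u_\C$ is one of two \emph{default} vertices that depend only on $\C$. The case that applies and the value $h_u(c)$ are determined by $O(\log n)$-bit labels of $u$, $\C$ and $c$.
\end{claim}
\begin{proof}
Walk around the root face, keeping it on the left. Upon meeting an edge of $T^*$ that leads to a child, tour the child recursively instead of traversing the edge. Fix a moment at which this tour is at $u$, and let $c(u)$ be the face being circled at that moment. In the tree of clusters, call the edge to a child with a largest subtree \emph{heavy}, and the other edges \emph{light}. Let $\C'$ be the cluster five heavy edges below $\C$, if it exists.

If $c(u)\in\C\setminus\C'$, put $u_\C=u$ and $h_u=0$. Here either $c(u)\in\Sigma$, or one of the first five edges from $\C$ towards the deepest cluster of $c(u)$ is light. This happens for $O(\log n)$ clusters.

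If $c(u)\in\C'$, let $u_\C$ be a fixed vertex incident to a face of $\C'$. Some route $X$ from $u_\C$ to $u$ uses only edges with a side in $\C'$. Such edges lie neither on $Y$ nor on $T^*[c,c']$, since both stay in layers at most $j+4$. By~\eqref{eq:split} we may take $h_u=0$.

If $c(u)\notin\C$, let $u_\C$ be the start of the tour. Let $X$ follow the tour up to the chosen moment, except that it traverses the edges of $T^*$ that lead into $\C$ instead of touring their subtrees. Every edge of $X$ has a side outside $\C$, so $\ip XY=0$. The root path of a face $c\in\C$ has exactly one edge that leads into $\C$. Its product with $X$ is $1$ if the tour visits $c$ before the chosen moment, and $0$ otherwise. By~\eqref{eq:split} we may take $h_u(c)$ to be minus this product.

The labels are positions in the tour and preorder intervals in the tree of clusters.
\end{proof}

Put $h=h_t-h_s$. A dual route from $c$ to $c'$ inside $\Sigma$ has weight $\ip{T[s_\C,t_\C]}Y+h(c')-h(c)$. Closed dual walks of $\Gamma_\C$ avoid $\rho$, so none of them is negative for $(s_\C,t_\C)$. By Lemma~\ref{lem:cut}, $s_\C$ reaches $t_\C$ in $\Gamma_\C$.

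\subsection{When a center has many edges}

\begin{claim}\label{claim:last}
In a tame instance, every vertex and face $u$ has a list $E(u)$ of $\Ot(1)$ edges with the following property. Suppose that $s$ reaches $t$, that $a$ and $f$ are sources of the dual, and that there is a segment from $a$ to $f$. Then some such segment of minimum weight ends with an edge of $E(s)\cup E(t)\cup E(a)\cup E(f)$.
\end{claim}
\begin{proof}
We use the dual decomposition. For a piece $H$ and a source $f$, select the following $\Ot(1)$ edges, going over all choices of holes for $s$ and $t$ that give no negative closed walk. Reverse the edges at $f$ in $\Gamma^*_H$. This makes $f$ a sink and creates no closed walk. Take each boundary hub, and remove $f$ from it if present; $f$ can only be its first face. Take the two exit portals of $f$ on this hub, and for each select the last edge of an optimal walk from it to $f$. Also select the last edge of a minimum weight segment from $f$ to itself in $\Gamma^*_H$. Let $E(u)$ consist of the edges selected for all $(H,f)$ such that $u$ sees $H$, and $f$ is either $u$ or an end of a boundary hub of $H$.

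Now take an optimal segment, and a cell that borders its last edge. Let $H$ be the maximal piece that includes this cell and contains none of $s,t,a$. One of these three sees $H$. If $f$ is on the boundary of $H$ then, being a source, it is an end of a boundary hub. Otherwise $H$ contains $f$. In both cases the edges selected for $(H,f)$ are in one of the four lists.

By $(\dagger)$, applied backwards, the walk of the segment meets the boundary of $H$. After its last boundary face $c$, the segment lies in $\Gamma^*_H$. If $c\ne f$, reroute this part through an exit portal on the hub of $c$. If $c=f$, the whole segment leads from $f$ to itself in $\Gamma^*_H$. Either way, some optimal segment ends with a selected edge.
\end{proof}

\subsection{The labels and the query}

The \emph{record} of a vertex or face $u$ of $\Gamma_\C$ consists of its secondary label, the list $E(u)$, and the secondary labels of the dual heads of the edges in $E(u)$. It also holds their names, the names of their tails, and the preorder numbers in $T$ needed to evaluate $\ip{T[s_\C,t_\C]}e$ for a listed edge $e$.

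\stored{A vertex $v$ of $G$ stores its reachability label and its labels from Claim~\ref{claim:default}. For the $O(\log n)$ clusters with $v_\C=v$ given by that claim, it stores its record in $\Gamma_\C$. For each of the at most five windows that contain its center, it stores the label of the cluster, the record of the center, and the records of the two default vertices.}

To answer a query, create a node $[f]$ for each $f\in F$. For each cluster $\C$ to which a failed center is assigned, do the following.
\begin{enumerate}
\item Collect the lists of $s_\C$, of $t_\C$, and of the failed centers in the window. Keep the edges that leave a failed center of the window.
\item Let $U$ consist of the heads of these edges and the failed centers assigned to $\C$. Build the graph of Theorem~\ref{thm:secondary} for $U$ and $(s_\C,t_\C)$, on fresh nodes.
\item For each failed center $a$ assigned to $\C$, add an arc from $[a]$ to $a$ of weight $-h(a)$. For each kept edge $e$ from $f$ to $c$, add an arc from $c$ to $[f]$ of weight $h(f)-\ip{T[s_\C,t_\C]}e$.
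\end{enumerate}
Each center lies in at most five windows, so this takes $\Ot(k)$ time in total. Consider the paths from $[a]$ to $[f]$ through the graph of the cluster of $a$. By Claims~\ref{claim:default} and~\ref{claim:last}, their minimum weight is the minimum weight of a segment from $a$ to $f$. The graph of a single cluster has no negative cycle. Hence the whole graph has a negative cycle iff $t$ is unreachable from $s$ in $G\setminus F$, and we test this in $\Ot(k)$ time. This proves Theorem~\ref{thm:main}, given Theorem~\ref{thm:secondary}.

\section{When the Query Vertices Lie on Known Hubs}\label{sec:known}

We now work in a tame instance and develop the tools for roles that lie on given hubs.

\subsection{An auxiliary procedure}

A walk may spiral many times around a face. We count its turns with the following lemma, which is in the spirit of distance labels for interval graphs~\cite{GP}.

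\begin{lemma}\label{lem:orbit}
Let $g$ be a nondecreasing map from $\{1,\dots,m\}$ to itself. There are $O(\log m)$-bit labels such that the labels of $x$ and $y$ determine the least $i\ge0$ with $g^i(x)>y$, and the least $i\ge 0$ with $g^i(x)\le y$, or that no such $i$ exists.
\end{lemma}
\begin{proof}
The second question is the first for the reversed order, with $y$ shifted by one. For the first, assume $x\le y$. The orbit of $x$ is monotone and ends at a fixed point $z$, which $x$ stores. If $z\le y$ there is no solution. Otherwise $x\le y<z$, and the orbit of $y$ also ends at $z$.

The points at most $z$ whose orbits end at $z$ form a tree with parent map $g$. Order siblings by value. By monotonicity, deeper points are smaller, and points of equal depth are ordered as in preorder. Let $d$ be the depth of $x$ minus the depth of $y$. The answer is $d$ if $x$ comes after the subtree of $y$ in preorder, and $d+1$ otherwise.
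\end{proof}

\subsection{When two roles are fixed}

Fix a hub $P$ and faces $a,b$ such that $a$ reaches $b$. Write $\delta(x,y)=\Delta(x,y;a,b)$. On $P$, this function is nondecreasing in $x$ and nonincreasing in $y$. It is at most $0$ if $x\le y$, and at least $0$ if $x\ge y$. For an integer $w$, let $g_w(x)$ be the first $y\in P$ with $\delta(x,y)\le w$, or $\infty$ if there is none. With $g_w(\infty)=\infty$, each $g_w$ is nondecreasing, and $\delta(x,y)\le w$ iff $g_w(x)\le y$.

\begin{claim}\label{claim:compose}
If $ww'\ge0$, then $g_{w+w'}=g_{w'}\circ g_w$.
\end{claim}
\begin{proof}
Concatenating walks gives $g_{w+w'}\le g_{w'}\circ g_w$. Conversely, take a simple $x$-to-$y$ path of weight at most $w+w'$. Between consecutive visits to $P$, it either uses an edge of $P$ or forms a simple closed route with a subpath of $P$. So its accumulated weight changes by at most one between visits. If $w,w'\ge0$ and the total weight is at most $w$, split the path at $y$. In every other case the accumulated weight equals $w$ at some visit, and we split there. The two parts have weights at most $w$ and $w'$.
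\end{proof}

\begin{lemma}\label{lem:pair}
For fixed $a,b$, there are vertex labels of size $\Ot(1)$ that determine $\Delta(s,t;a,b)$.
\end{lemma}
\begin{proof}
First let $x,y$ lie on a common hub. If $x\le y$, then $\delta(x,y)=1-i$ for the least $i$ with $g_{-1}^i(x)>y$. If $x>y$, then $\delta(x,y)$ is $0$ when $g_0(x)\le y$, and otherwise it is the least $i$ with $g_1^i(x)\le y$. So Lemma~\ref{lem:orbit} gives labels for one hub.

For $s\ne t$, every $s$-to-$t$ walk meets the path of the chord at which the decomposition separates their homes. Hence $\delta(s,t)$ is the minimum of $\delta(s,x)+\delta(x,y)+\delta(y,t)$ over the hubs of this path, the entry portals $x$ of $s$, and the exit portals $y$ of $t$. For each of its $O(\log n)$ relevant hubs, a vertex stores the portals of Lemma~\ref{lem:portals}, with their distances and labels.
\end{proof}

\begin{lemma}\label{lem:mixed}
Fix $t$, $b$ and a dual hub $P^*$. There are labels of size $\Ot(1)$ for the vertices $s$ and the faces $a\in P^*$ that determine $\Delta(s,t;a,b)$ for feasible quadruples.
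\end{lemma}
\begin{proof}
Let $X$ be the sum of one path to $t$ from each vertex that reaches $t$. Define $Y$ likewise for $b$, and apply Lemma~\ref{lem:lp}. The support of $X'$ contains a tree directed towards $t$ that spans all these vertices. Its path $R_s$ from $s$ is disjoint from an $a$-to-$b$ walk in the support of $Y'$. So $R_s$ is optimal for every $a$ that reaches $b$. If $\alpha$ is the first face of $P^*$, then
\[
\Delta(s,t;a,b)=\ip{R_s}{T^*[\alpha,b]}-\ip{R_s}{P^*[\alpha,a]}.
\]
The vertex $s$ stores the first term. The second term counts the edges of $R_s$ on a prefix of $P^*$.

Let $e_1,\dots,e_m$ be the edges of $P^*$. For $e_i$ in the tree, let $e_{g(i)}$ be the next edge of $P^*$ on the way to $t$, if there is one. Cut the sphere open along $P^*$. The tree paths from $e_i$ to $e_{g(i)}$ all lead from one side of the cut to the other. If $i<i'$ and $g(i)>g(i')$, two of them must meet. They then coincide from that point on, a contradiction. So $g$ is nondecreasing, and it extends to a total nondecreasing map. The edges of $P^*$ on $R_s$ form an initial part of a monotone orbit. The vertex $s$ stores its length, its direction and the label of its first point, and Lemma~\ref{lem:orbit} gives the count.
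\end{proof}

The next lemma is what makes the query time near-linear.

\begin{lemma}\label{lem:sparse}
Given $m$ vertices of $P$ in order, we can build a weighted digraph that has no negative cycle and has distances $\delta$ between these vertices. This takes $\Ot(m)$ time and evaluations of $\delta$ on pairs of them.
\end{lemma}
\begin{proof}
Let $z$ be the median. Join it to and from every other given vertex by an arc of weight $\delta$, where finite, and recurse on both sides. It remains to serve pairs $x,y$ on opposite sides of $z$. We treat $x<z<y$ and $y<z<x$ separately, in the same way. Put $i=\delta(x,z)$ and $j=\delta(z,y)$. Both are finite if $\delta(x,y)$ is. Call the pair \emph{short} if $\delta(x,y)<i+j$. Only short pairs need more arcs.

If $x>z$ and $i=0$, then $\delta(x,y)\ge j$, so we ignore this $x$. For any other $x$, define its \emph{key} $\mu(x)=g_{i-1}(x)>z$. By Claim~\ref{claim:compose}, the pair is short iff $g_j(\mu(x))\le y$. Moreover, $\delta(x,y)\ge i+j-1$. If $x>z$ and $j=0$, this follows from $\delta(x,y)\ge i$. Otherwise it follows from $g_{i+j-2}(x)=g_{j-1}(\mu(x))\ge g_{j-1}(z)>y$.

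We do not know the keys, but we can compare them. Let $x'$ lie between $x$ and $z$, and put $i'=\delta(x',z)$. By Claim~\ref{claim:compose}, $\mu(x)=g_{i'-1}(g_{i-i'}(x))$. So $\mu(x)\le\mu(x')$ if $\delta(x,x')\le i-i'$, and $\mu(x)\ge\mu(x')$ otherwise. Merge sort therefore orders the vertices $x_1,x_2,\dots$ by key. For each $y$, the short pairs form a prefix $x_1,\dots,x_{r(y)}$, which we find by binary search. Add a path $u_1\to u_2\to\cdots$ of weight zero on new nodes. Add arcs $x_r\to u_r$ of weight $\delta(x_r,z)$, and arcs $u_{r(y)}\to y$ of weight $\delta(z,y)-1$. These connect exactly the short pairs, with the correct weights.
\end{proof}

\subsection{Sliding a role along its hub}

Let $K(u)$ be the strongly connected component of $u$, in $\Gamma$ if $u$ is a vertex and in $\Gamma^*$ if $u$ is a face. In a feasible quadruple, a vertex role $u$ is \emph{blocked} if $a$ and $b$ lie in different faces of the plane graph $K(u)$. In that case every $a$-to-$b$ dual walk uses an edge of $K(u)$. Otherwise none does. Indeed, such an edge lies on a directed cycle of $K(u)$, whose product with an $a$-to-$b$ dual route depends only on $a$ and $b$, and is therefore zero. Blocked face roles are defined by symmetry.

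\begin{claim}\label{claim:blocked}
Suppose that $b$ is blocked. Then no dual walk that ends at $b$ visits a face incident to $K(s)$ and later uses an edge of $K(t)$. The same holds with $s$ and $t$ exchanged. In particular, one of $s,t$ is unblocked.
\end{claim}
\begin{proof}
An $s$-to-$t$ walk uses an edge of a simple directed cycle $C$ of $K(b)$. Its product with $C$ is positive, so $C$ separates $s$ from $t$. No edge of $C$ lies in $K(s)$ or $K(t)$, so these lie on opposite sides of $C$. A dual walk as in the statement must then meet $C$ before it uses the edge $e$ of $K(t)$. It continues to $b$, which reaches $C$. So $e$ lies on a closed dual walk and on a closed walk, which is impossible. If both $s$ and $t$ were blocked, any $a$-to-$b$ dual walk would be of the excluded kind.
\end{proof}

Let $x$ lie on a hub $P$ with first vertex $p$, and let $S$ be the set of vertices reachable from $x$. If $p\notin S$, we use the following notation. Let $e$ be the edge of $P$ that enters $S$; its head is in $K(x)$. Let $e$ lead from $\ell$ to $r$ in the dual. Let $\varphi$ be the face of $\Gamma[S]$ that contains $p$. A face $c$ of $\Gamma$ is \emph{hidden} if it lies in $\varphi$ and is incident to no vertex of $S$. For hidden $c$, put $\bar c=r$ and $\kappa(c)=\ip{T[x,t]}{Y}$, where $Y$ is any dual route from $c$ to $r$ that avoids the edges of $\Gamma[S]$. For other faces, put $\bar c=c$ and $\kappa(c)=0$.

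\begin{lemma}\label{lem:slide}
Let $(x,t;a,b)$ be feasible, with $x$ unblocked. If $p\in S$, then $\Delta(x,t;a,b)=\Delta(p,t;a,b)$. Otherwise,
\[
\Delta(x,t;a,b)=\kappa(b)-\kappa(a)+\max\Big\{\Delta(p,t;\bar a,\bar b),\ \ \Delta(p,t;\bar a,\ell)-\ip{T[x,t]}e+\Delta(p,t;r,\bar b)\Big\}.
\]
\end{lemma}
\begin{proof}
For every dual walk $Q$,
\begin{equation}\label{eq:slide}
\ip{T[x,t]}Q=\ip{T[p,t]}Q-\ip{P[p,x]}Q .
\end{equation}
The part of $P[p,x]$ inside $S$ lies in $K(x)$, so no $a$-to-$b$ dual walk uses it. This settles the case $p\in S$.

Let $p\notin S$. The graph $\Gamma[S]$ is connected. Follow the boundary of $\varphi$, just inside $\varphi$. Every edge that we cross has its head in $S$ and its tail outside $S$. So each is crossed once, and all in the same sense. We obtain a closed dual walk $C$ that avoids the edges of $\Gamma[S]$ and visits every non-hidden face in $\varphi$. It uses $e$ once, and no other edge of $P$.

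An $a$-to-$b$ dual walk can enter or leave $\varphi$ only at a face of $C$. Hence $\bar a$ reaches $\bar b$. Also, $x$ remains unblocked for $(\bar a,\bar b)$, since $c$ and $\bar c$ lie in the same face of $\Gamma[S]$. Every $x$-to-$t$ walk $R$ lies in $\Gamma[S]$, so~\eqref{eq:split} gives $\ip R{T^*[c,\bar c]}=-\kappa(c)$. Thus $\Delta(x,t;a,b)=\kappa(b)-\kappa(a)+\Delta(x,t;\bar a,\bar b)$, and we may assume that neither $a$ nor $b$ is hidden.

By~\eqref{eq:slide}, moving the source from $p$ to $x$ never increases the weight of a dual walk. So both terms of the maximum are at most $\Delta(x,t;a,b)$. For the converse, take optimal walks $R$ and $Q$ for $(x,t;a,b)$. If $Q$ visits $\varphi$, its first and last faces in $\varphi$ lie on $C$. Replace the part between them by a part of $C$. The new walk is still disjoint from $R$, and hence optimal. It uses no edge of $P[p,x]$, except that it may use $e$ once. By~\eqref{eq:slide}, minus its weight is at most the first term if it avoids $e$, and at most the second term otherwise.
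\end{proof}

\section{When the Query Vertices Are Arbitrary}\label{sec:general}

To use Lemma~\ref{lem:slide}, we must move the roles onto hubs. The portals of Lemma~\ref{lem:portals} depend jointly on $s$, $a$ and $b$. We first show that each portal can nevertheless be stored by one of the three.

\subsection{Listing the portals}

\begin{lemma}\label{lem:lists}
Fix a hub $P$ in a tame instance. Every vertex and face $u$ has a list $L(u)$ of $\Ot(1)$ vertices of $P$ such that, whenever $a$ reaches $b$, the set $L(s)\cup L(a)\cup L(b)$ is a set of entry portals for $s$.
\end{lemma}
\begin{proof}
Say that an object is \emph{known} to $u$ if it belongs to a list of size $\Ot(1)$ that depends only on $u$, $P$ and the instance. We may assume that $P$ has an edge and that $s\notin P$.

Replace $P$ by two parallel copies with common endpoints, enclosing a new face $o$. Every other edge stays attached to the copy on its side. Put both copies in $T$, except for the last edge of one of them. The new instance is tame, and $a$ still reaches $b$. Every entry survives, and every new walk maps to an old walk of the same weight. So it suffices to treat a hub $P$ that has a single face $o$ along one side. By symmetry, assume that all its edges leave $o$ in the dual. Let $q$ be its last vertex.

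The function $v\mapsto\Delta(s,v;a,b)$ is nonincreasing along $P$. Call an edge $vv'$ of $P$ a \emph{drop} for $(s;a,b)$ if $\infty>\Delta(s,v;a,b)>\Delta(s,v';a,b)$. The \emph{breakpoints} are the heads of the drops and the first vertex of $P$ reachable from $s$. They form a set of entry portals. The first reachable vertex is known to $s$, so it remains to show that each drop is known to $s$ or to $b$.

If $s$ reaches $v\in P$, then
\[
\Delta(s,v;a,b)=\max_Q\big(\ip{P[v,q]}Q-\ip{T[s,q]}Q\big).
\]
The maximum is attained by a simple path, which leaves $o$ at most once. So $\Delta(s,v;a,b)-\Delta(s,q;a,b)$ is $1$ if some optimal dual walk for $(s,q;a,b)$ uses an edge of $P[v,q]$, and $0$ otherwise. In particular, there are at most two breakpoints.

Let $\beta(s,b)$ be the last edge of $P$ used by an optimal dual walk for $(s,q;o,b)$. If an optimal $a$-to-$b$ walk visits $o$, then its part after $o$ is optimal, and can be exchanged for any optimal $o$-to-$b$ walk. We conclude:
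\begin{quote}
$(*)$ A drop for $(s;a,b)$ equals $\beta(s,b)$. Conversely, if $s$ reaches the tail of $\beta(s,b)$, then this edge is a drop for $(s;o,b)$.
\end{quote}
So let $vv'$ be a drop for $(s;o,b)$. We proceed in three steps.

\emph{Moving $s$ to a hub.} Let $H$ be the maximal piece that contains $s$ and not $b$. Both see $H$, and $b_H$ is determined by a hole, so it is known to $s$. Take an optimal $s$-to-$v'$ walk. If it lies in $\Gamma_H$, then $v'$ is a breakpoint of $\Delta_H(s,\cdot\,;o_H,b_H)$, so it is known to $s$. Otherwise, by $(\dagger)$ and Lemma~\ref{lem:portals} in $\Gamma_H$, we may assume that the walk passes through a portal $x$ on a boundary hub of $H$, where $x$ is known to $s$. If $x$ does not reach $v$, then $v'$ is the first vertex of $P$ reachable from $x$, and is known to $s$. Otherwise $vv'$ is a drop for $(x;o,b)$. The first vertex $p$ of the hub of $x$ is known to both $s$ and $b$.

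\emph{Moving $b$ to a hub.} Let $H'$ be the maximal piece of the dual decomposition that contains $b$ and not $x$. Both $b$ and $x$ see $H'$. Weights in $\Gamma^*_{H'}$ depend on $x$ only through its hole. Take an optimal dual walk for $(x,q;o,b)$ whose first edge is $vv'=\beta(x,b)$. If it does not meet the boundary of $H'$ after this edge, then it lies in $\Gamma^*_{H'}$. In that case $vv'$ is the last edge of $P$ on an optimal $o$-to-$b$ walk of $\Gamma^*_{H'}$, so it is known to $b$. Otherwise we may reroute the end of the walk through an exit portal $z$ on a boundary hub of $H'$, where $z$ is known to $b$. The part up to $z$ is optimal, and can be exchanged for any optimal $o$-to-$z$ walk. So $\beta(x,z)=vv'$, and by $(*)$ this edge is a drop for $(x;o,z)$. The last face $\omega$ of the hub of $z$ is known to both $s$ and $b$.

\emph{Sliding.} Suppose that $x$ is unblocked for the faces $(o,z)$. Apply Lemma~\ref{lem:slide} with $t=v$ and with $t=v'$. The edge $vv'$ lies in $\Gamma[S]$, so the additive constants are the same in both formulas. Hence one of the terms with source $p$ has a drop at $vv'$. By $(*)$, $vv'=\beta(p,d)$ for some $d\in\{z,\ell,r\}$. This edge is known to $b$ if $d=z$, and to $s$ otherwise.

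Suppose that $x$ is blocked. By the symmetric form of Claim~\ref{claim:blocked}, no walk from $x$ uses an edge of $K(z)$ and later visits a vertex incident to $o$. Both $v$ and $v'$ are incident to $o$, so $z$ is unblocked for $(x,v)$ and for $(x,v')$. Apply the symmetric form of Lemma~\ref{lem:slide} that slides $z$ to $\omega$. In it, $S$ is the set of faces that reach $z$. This set contains $o$, so neither $v$ nor $v'$ is hidden. For $t\in\{v,v'\}$, the lemma writes $\Delta(x,t;o,z)$ as a minimum of at most two terms of the form $\gamma+\Delta(y,t;o,\omega)$. Here $\gamma$ and $y$ do not depend on $t$, and $y$ is either $x$ or an end of an edge determined by $z$ and its hub. For the term that is smallest at $v'$, the vertex $v'$ is a breakpoint of $\Delta(y,\cdot\,;o,\omega)$. It is known to $s$ if $y=x$, and to $b$ otherwise.
\end{proof}

\subsection{Labeling the four-point function}

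\begin{theorem}\label{thm:four}
The vertices and faces of a tame instance have labels of size $\Ot(1)$ that determine $\Delta(s,t;a,b)$ in $\Ot(1)$ time.
\end{theorem}

For the induction we need a more general setting. Each role is either \emph{fixed} in advance or held by one of $j$ \emph{players}, and a player may hold several roles. Each player sends a message of $\Ot(1)$ bits, which depends only on its own roles and on the fixed data. A referee computes $\Delta$ from the messages in $\Ot(1)$ time. The theorem is the case $j=4$.

The referee may make $\Ot(1)$ \emph{calls} to other such protocols. For this, each player in a call must be able to list, from its own roles, $\Ot(1)$ candidates for the fixed data of the call and the roles that it holds there. It sends its message for every candidate. Our calls are nested to constant depth, so message sizes and running times remain $\Ot(1)$.

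Messages always include the names of the roles, the pieces that contain them, preorder intervals that identify their holes, and Thorup's labels in $\Gamma$ and $\Gamma^*$. So the referee can recognize infeasible calls. It can also answer $0$ when $s=t$ or $a=b$. We therefore assume that the quadruple is feasible and that its four homes are distinct.

We use induction on $j$. A single player just sends the answer. Let $j\ge2$. We describe two reductions and then combine them.

\paragraph{Moving a role to a known hub.}
Suppose that $s$ is held by a player. Let $H$ be the maximal piece that contains $s$ and contains no role of some player $W$. Its parent contains a role of every player, so every player can list $H$, its holes and its boundary hubs. By $(\dagger)$ and Lemma~\ref{lem:lists}, applied in $\Gamma_H$,
\[
\Delta(s,t;a,b)=\min\Big\{\Delta_H(s,t;a_H,b_H),\ \ \min_{P,x}\big(\Delta_H(s,x;a_H,b_H)+\Delta(x,t;a,b)\big)\Big\}.
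\]
Here $P$ ranges over the boundary hubs of $H$, and $x$ over $L(s)\cup L(a_H)\cup L(b_H)$. If $W$ holds $t$, then every $s$-to-$t$ walk meets the boundary, and we omit the first term.

If $W$ holds $a$, then $a_H$ is determined by a hole, and we treat it as fixed. The same goes for $b$. Each candidate $x$ is held by the player from whose list it comes, and lists of fixed faces go to the holder of $s$. Thus $W$ takes no part in the calls to $\Delta_H$, and they are handled by induction on $j$.

In the remaining calls, $s$ is replaced by a vertex on a hub $P$, and we add $P$ to the fixed data. The other roles are unchanged. By symmetry, we can do this for each non-fixed role in turn. We may therefore assume that all non-fixed roles lie on fixed hubs, without changing their number.

\paragraph{Sliding a role.}
The referee can test whether a role is blocked. Form an undirected graph whose nodes are the faces and the strongly connected components of $\Gamma$. Join each component to the faces incident to its edges, and join the two sides of each edge that is in no component. Then $u$ is blocked iff the node $K(u)$ separates $a$ from $b$. This asks whether a node lies on a path of the block-cut tree, which heavy path labels of $O(\log^2n)$ bits decide.

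Suppose that $s=x$ is unblocked and lies on a fixed hub from $p$ to $p'$. Suppose also that $t$ lies on a fixed hub ending at $q$; if $t$ is fixed, take $q=t$. We show that the referee can evaluate Lemma~\ref{lem:slide}. In its calls $p$ is fixed, and the holder of $x$ holds $\ell$ and $r$.

As $x$ advances along its hub, $S$ shrinks, so a hidden face stays hidden. The holder of a face $c$ sends the first position $x_c$ at which $c$ is hidden. (For a fixed face, any player does so.) This determines $\bar c$.

The hub paths from $x$ to $p'$ and from $t$ to $q$ lie in $\Gamma[S]$. So in $\kappa(c)$ and in $\ip{T[x,t]}e$ we may replace $T[x,t]$ by the fixed route $T[p',q]$. Fix a face $c_0$ incident to $p$. Let $Y_c$ be a dual route from $c$ to $c_0$ that avoids $\Gamma[S]$ for the position $x_c$, and hence for all later positions. Let $Y_x$ be a dual route from $r$ to $c_0$ that avoids $\Gamma[S]$. For hidden $c$,
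\[
\kappa(c)=\ip{T[p',q]}{Y_c}-\ip{T[p',q]}{Y_x}.
\]
The holder of $c$ sends the first product. The holder of $x$ sends the second product, the value $\ip{T[p',q]}e$, and whether $p\in S$.

\paragraph{The order of the reductions.}
We use a second induction, on the number $m$ of non-fixed roles. Since $j\ge2$, we have $m\ge2$. First move these roles to fixed hubs.

If $m=2$, then up to symmetry Lemma~\ref{lem:pair} or Lemma~\ref{lem:mixed} applies.

If $m=3$, assume by symmetry that $a$ is fixed. If $b$ is unblocked, slide it. Both faces are fixed in the resulting calls, so they have $m\le2$. If $b$ is blocked, then by Claim~\ref{claim:blocked} one of $s,t$ is unblocked, say $s$. Sliding $s$ gives calls $\Delta(p,t;c,d)$ with $c\in\{a,r\}$ and $d\in\{b,\ell,r\}$. Those with $c=a$ have $m\le2$. In a feasible call with $c=r$, the role $t$ is unblocked. For $d=b$ this follows from Claim~\ref{claim:blocked}, because $r$ is incident to $K(s)$. For $d\in\{\ell,r\}$ it holds because both faces lie in the face $\varphi$ of $\Gamma[S]$, and $K(t)\subseteq\Gamma[S]$. So we slide $t$ as well. Both vertices are then fixed, and $m\le2$.

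If $m=4$, some role is unblocked by Claim~\ref{claim:blocked}. Sliding it gives calls with $m\le3$. This completes the proof of Theorem~\ref{thm:four}.

\subsection{The secondary labeling}

We finally prove Theorem~\ref{thm:secondary}.

\stored{Every vertex and face $u$ stores its label from Theorem~\ref{thm:four}. For every piece $H$ that contains $u$, and every hub $P$ on the path of the chord that splits $H$, it stores the lists of Lemma~\ref{lem:lists} for $P$ in $\Gamma_H$, for both entries and exits. It does so for its own image in $\Gamma_H$ and for the face of each hole. Each listed vertex comes with the name of $P$, its position on $P$, and its label from Theorem~\ref{thm:four}.}

Given $a$, $b$ and $U$, write $\delta(x,y)=\Delta(x,y;a,b)$. Create a node for each member of $U$, and for each pair $(P,x)$ listed by $a$, by $b$, or by a member of $U$. Join each $u\in U$ to and from the $\Ot(1)$ nodes listed by $u$, $a$ or $b$, with weights $\delta$ where finite. For each hub, add the graph of Lemma~\ref{lem:sparse} on its nodes. Theorem~\ref{thm:four} supplies all the required values, so this takes $\Ot(|U|)$ time. By the triangle inequality, the graph has no negative cycle, and its distances are at least $\delta$.

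Conversely, let $R$ be an optimal walk from $u$ to $u'\ne u$. Let $H$ be the deepest piece that contains $u$ and $u'$ and whose boundary $R$ avoids; the root is one such piece. By $(\dagger)$, $R$ lies in $\Gamma_H$. It also meets a hub $P$ on the path of the chord that splits $H$, since otherwise a child of $H$ would qualify. Apply Lemma~\ref{lem:lists} in $\Gamma_H$ to the parts of $R$ before its first visit and after its last visit to $P$. We get a vertex $x\in P$ listed by $u$, $a$ or $b$, and a vertex $y\in P$ listed by $u'$, $a$ or $b$, such that
\[
\delta(u,x)+\delta(x,y)+\delta(y,u')\le\delta(u,u').
\]
So the distance from $u$ to $u'$ in our graph is exactly $\delta(u,u')$.

Every label in the construction consists of $\Ot(1)$ items. Each item is computed in polynomial time by graph searches, shortest paths or minimum cost flows. This completes the proofs of Theorems~\ref{thm:secondary} and~\ref{thm:main}.

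\end{document}
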